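# Hamilton cycles and disjoint paths in digraphs of bounded independence number

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems about digraphs whose underlying graph has independence number at most a fixed $\alpha$. First, every such digraph of sufficiently high strong connectivity is Hamiltonian, and even has spanning $k$-linkages with arbitrary prescribed ends. This answers a question of Jackson and Ordaz. Second, the $k$ vertex-disjoint paths problem is solvable in polynomial time for fixed $k$. This answers a question of Chudnovsky, Scott and Seymour. Third, Hamiltonicity, and more generally the existence of a $k$-linkage covering any prescribed vertex set, can be decided in quasi-polynomial time.

## 1. Introduction

Digraphs are finite and have no loops or parallel arcs; 2-cycles are allowed. Paths and cycles are directed, and "disjoint" means vertex-disjoint. We write $\alpha(D)$ for the largest size of a vertex set spanning no arc. A digraph is *$\kappa$-strong* if it has more than $\kappa$ vertices and remains strongly connected after deleting any set of fewer than $\kappa$ vertices. Given distinct *terminals* $s_1,t_1,\dots,s_k,t_k$, a *linkage* consists of $k$ disjoint paths, the $i$-th from $s_i$ to $t_i$.

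For undirected graphs, bounded independence number is well understood. Chvátal and Erdős [4] proved that a graph on at least three vertices is Hamiltonian if its connectivity is at least its independence number. Jedličková and Kratochvíl [13] proved a version for spanning linkages. They deduced that Hamiltonicity and spanning $k$-linkage are polynomial-time problems when the independence number is bounded. These problems are now known to be fixed-parameter tractable [7].

The corresponding directed questions have been open even for independence number two.

**Connectivity.** Jackson and Ordaz [12] asked whether sufficiently high connectivity, in terms of $\alpha(D)$, forces a Hamilton cycle; see also [15]. The question is recorded as open in [17]. Positive results were known for tournaments [19], and for the larger parameter $\alpha_2(D)$, the maximum size of a set spanning no 2-cycle. Jackson [11] proved the first bound in terms of $\alpha_2$, Ai and Shi [1] made it polynomial, and Li and Ning [16] made it nearly linear. These bounds say nothing about digraphs without 2-cycles.

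**Theorem 1.** For all $\alpha,k\ge1$ there is $f(\alpha,k)=2^{O(\alpha^{19}k)}$ such that every $f(\alpha,k)$-strong digraph $D$ with $\alpha(D)\le\alpha$ has a spanning linkage for every choice of $k$ terminal pairs. In particular, every $f(\alpha,1)$-strong digraph with $\alpha(D)\le\alpha$ is Hamiltonian.

**Disjoint paths.** Deciding whether a linkage exists is NP-complete in general digraphs already for $k=2$ [8]. For fixed $k$, Chudnovsky, Scott and Seymour gave polynomial algorithms for semicomplete digraphs [5], and for digraphs given with a partition into boundedly many semicomplete digraphs [6]. Fradkin and Seymour [9] solved the arc-disjoint version for bounded $\alpha(D)$. The vertex-disjoint version was posed in [6], whose authors suspected that it might be NP-complete for $\alpha(D)=2$.

**Theorem 2.** For fixed $\alpha$ and $k$, there is a polynomial-time algorithm that, given $D$ with $\alpha(D)\le\alpha$ and $k$ terminal pairs, finds a linkage with the fewest vertices or reports that no linkage exists.

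**Hamiltonicity.** A Hamilton path with prescribed ends in a semicomplete digraph can be found in polynomial time [2]. The complexity of Hamiltonicity was open already for semicomplete digraphs with two added vertices [3].

**Theorem 3.** For fixed $\alpha$ and $k$, given an $n$-vertex digraph $D$ with $\alpha(D)\le\alpha$, $k$ terminal pairs and any set $R\subseteq V(D)$, one can decide in time $2^{(\log n)^{O(1)}}$ whether some linkage covers $R$.

By trying all choices of ends, Hamilton path, Hamilton cycle and minimum path cover are also solvable in quasi-polynomial time for fixed $\alpha$. So none of them is NP-hard on these classes, unless every problem in NP has a quasi-polynomial algorithm. We do not settle whether Theorem 3 holds with polynomial running time.

All three theorems rest on Proposition 5. Its proof uses dominating transitive tournaments chosen at vertices of small degree, an idea from the work on tournaments in [14, 18]. The idea of separating a partial linkage from the rest of the solution by a set with a short description comes from [5, 6].

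## 2. Preliminaries

We use the following standard facts.

- Deleting $j<\kappa$ vertices from a $\kappa$-strong digraph leaves a $(\kappa-j)$-strong digraph.
- In a $\kappa$-strong digraph, any two disjoint sets of size $j\le\kappa$ are joined by $j$ disjoint paths (Menger).
- A digraph with more than $\kappa$ vertices that is not $\kappa$-strong has a *separation* $(W_1,W_0,W_2)$. This is a vertex partition with $W_1,W_2\ne\emptyset$, with $|W_0|<\kappa$, and with no arc from $W_1$ to $W_2$.
- A set $S$ spanning at most $d|S|$ arcs contains an independent set of size at least $|S|/(2d+1)$ (Turán).
- If $\alpha(D)\le\alpha$, any $q^\alpha$ vertices include $q$ pairwise adjacent vertices (Ramsey). Any $2^q$ pairwise adjacent vertices contain a transitive tournament of order $q$.

A path may have a single vertex. We need the Gallai–Milgram theorem [10] with control of both ends, so we recall its proof.

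**Lemma 4.** Let $\alpha(D)\le a$, and let $\mathcal P$ be a family of more than $a$ disjoint paths on vertices of $D$. Their arcs need not belong to $D$. Then the same vertices can be partitioned into $|\mathcal P|-1$ paths, using only arcs of $\mathcal P$ and $D$, so that every new first vertex is an old first vertex and every new last vertex is an old last vertex.

*Proof.* Use induction on the number of vertices. There is an arc $uv$ of $D$ between two last vertices. If $v$ forms a path by itself, append it to $u$. Otherwise let $v^-$ be its predecessor, delete $v$, and apply induction. Exactly one last vertex is lost. If $v^-$ is still last, append $v$ to it. If not, then $u$ is still last, and we append $v$ to $u$. ∎

To *merge* a family of paths is to apply Lemma 4 until at most $a$ paths remain.

## 3. Relinking

Call $D$ *$(\alpha,c)$-tame* if it has a spanning subdigraph $D_0$ that is a disjoint union of at most $c$ acyclic digraphs, each of independence number at most $\alpha$. Tameness is preserved by deleting vertices and by adding arcs.

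Let $\mathcal U$ be a partition of $V(D)$ into paths, called *units*, whose arcs need not belong to $D$. Let $\Gamma(D,\mathcal U)$ be the digraph on $\mathcal U$ in which $U\to U'$, for $U\ne U'$, if $D$ has an arc from the last vertex of $U$ to the first vertex of $U'$.

**Proposition 5.** There are functions $f(\alpha,k)=2^{O(\alpha^{19}k)}$ and $g(\alpha,k,c)$, both increasing in $k$, with $g$ polynomial in $c$ for fixed $\alpha,k$, such that the following holds. Put $\Gamma=\Gamma(D,\mathcal U)$ and suppose that either

- **(I)** $\alpha(D)\le\alpha$, every unit is a single vertex, and $\Gamma$ is $f(\alpha,k)$-strong; or
- **(II)** $D$ is $(\alpha,c)$-tame and $\Gamma$ is $g(\alpha,k,c)$-strong.

Let $S_1,T_1,\dots,S_k,T_k$ be distinct units. Then $V(D)$ can be partitioned into $k$ paths using only arcs of $D$ and of the units, with the $i$-th path running from the first vertex of $S_i$ to the last vertex of $T_i$.

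Case (I) is Theorem 1. For a Hamilton cycle, take $k=1$ and choose the terminals so that $t_1s_1$ is an arc.

*Proof.* We choose a few transitive tournaments, called hubs, and cover all other vertices by paths between hubs. We arrange that these paths form an Eulerian multidigraph on the hubs. An Euler tour then gives the result.

In case (I) put $a=\alpha$ and $D_0=D$. In case (II) put $a=c\alpha$ and let $D_0$ witness tameness. In both cases $\alpha(D)\le\alpha(D_0)\le a$. Set
$$\varepsilon=\frac1{10a},\qquad r=5000a^4,\qquad b=4a^2+a+k+2r,\qquad m=2r^2(a+b+k)+8a^2,$$
$$p=(4a+4)(2mr+b),\qquad h=10a(p+a+1).$$
Put $\rho=2^{3h\alpha}$ in case (I) and $\rho=c(3h)^\alpha$ in case (II). Any $\rho$ vertices contain a transitive tournament of order $3h$ in $D_0$. The required connectivity, which defines $f$ and $g$, is
$$\kappa=100a(r+3)\rho .$$

### Step 1: hubs

Mark the units $S_i,T_i$. We choose disjoint transitive tournaments of order $3h$ among the first vertices of the other units, and mark the units they meet. During this selection, adjacency refers to $D_0$.

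Each tournament is split, in its transitive order, into three sets $A,B,C$ of size $h$. The pair $(A,B)$ is a *hub*. A first vertex is *good* if it has at least $\varepsilon h$ in-neighbours in one of these sets $B$.

Let $N_1$ be the set of first vertices of unmarked units. Given $N_i$, if $|N_i|<\rho$, mark its units and stop. Otherwise choose a set $M\subseteq N_i$ of size $\rho$:

- in case (I), take the vertices of least in-degree in $D$;
- in case (II), take the vertices that come first in a topological order of $D_0$.

Mark the units of $M$, and choose a tournament in $M$, with hub $(A_i,B_i)$. Consider the vertices of $N_i\setminus M$ with fewer than $\varepsilon h$ in-neighbours in $B_i$. Put those with at least $\varepsilon h$ out-neighbours in $B_i$ into an *exceptional set* $X$, and put the others into $N_{i+1}$.

This step is performed at most $a$ times. Otherwise take $x\in N_{a+1}$. Choose $x_a\in B_a,\dots,x_1\in B_1$ in this order, each nonadjacent to all vertices chosen before it. This is possible: when we choose $x_i$, the at most $a$ earlier vertices lie in $N_{i+1}$, so they exclude fewer than $2a\varepsilon h<h$ candidates. We obtain an independent set of size $a+1$, a contradiction.

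In case (II), each exceptional set $X$ is empty. In case (I), let $d\ge\kappa$ be the largest in-degree in the corresponding set $M$. Every vertex of $X$ has in-degree at least $d$, and counting arcs into $B_i$ gives $|X|\le d/\varepsilon$.

While $|X|>d/(20a)$, we shrink $X$ as follows. Since $|X|>2\rho>10a$, Turán's bound shows that at least half of its vertices have at least $|X|/(5a)=2\varepsilon|X|$ out-neighbours in $X$. Choose another tournament among these vertices. Its set $B$ sends at least $2\varepsilon h|X|$ arcs into $X$, so at least $\varepsilon|X|$ vertices of $X$ are good. Remove them and the tournament from $X$. After at most $20a/\varepsilon^2=2000a^3$ repetitions we have $|X|\le d/(20a)$.

Now perform a second pass, with all directions reversed, on the last vertices of the units that are still unmarked. Here each tournament is split in the order $C,A,B$. A last vertex is good if it has at least $\varepsilon h$ out-neighbours in one of these sets $A$.

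Altogether there are at most $r$ hubs and at most $(r+3)\rho\le\kappa/100$ marked units.

**Levels.** List the final exceptional sets of both passes as $X_1,\dots,X_\ell$, where $\ell\le2a$, so that their associated degrees satisfy $d_1\le\dots\le d_\ell$. In case (II) take $\ell=0$. Put $d_0=\kappa$. Let $\mathcal X_j$ consist of the marked units and the units meeting $X_1\cup\dots\cup X_j$. Then $|\mathcal X_j|\le d_j/9$.

An *end* is a first or last vertex of a unit, considered in that role. Thus a one-vertex unit has two ends. The *neighbours* of a first vertex are the in-neighbours of its unit in $\Gamma$; for a last vertex they are the out-neighbours.

An end that is not good has *level* $0$ if its unit is marked. Otherwise it lies in a set $X_j$ of the corresponding pass, and its level is $j$. We have:

**(P1)** An end of level $j$ belongs to a unit of $\mathcal X_j$ and has at least $d_j$ neighbours. Each end of a unit outside $\mathcal X_j$ is good or has level greater than $j$.

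**Detaching the hubs.** Delete the first-pass hub vertices from their units, and merge all the nonempty remainders. Each of the at most $a$ resulting paths begins at the second vertex of a unit. Put the first vertex of that unit back in front, and remove that vertex from its hub. Treat the second-pass hubs symmetrically.

Call the resulting paths *spare*. Each runs from the first vertex of a marked unit to the last vertex of a marked unit. Call the units not involved in this operation *intact*; they include all unmarked units. The hubs, the spare paths and the intact units partition $V(D)$. Moreover:

**(P2)** Every good first vertex has more than $p$ in-neighbours in some set $B$. Every good last vertex has more than $p$ out-neighbours in some set $A$.

**(P3)** Every vertex of a set $B$ has arcs to the first vertices of more than $p$ intact units. Every vertex of a set $A$ has arcs from the last vertices of more than $p$ intact units.

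Property (P2) holds because $\varepsilon h-a>p$. For a first-pass hub, (P3) holds for $B$ by using $C$. It holds for $A$ because each first vertex has at least $\kappa$ neighbours. The second pass is symmetric.

### Step 2: short ears

An *ear* from one hub to another, possibly the same, is a path from the set $B$ of the first hub to the set $A$ of the second. Its interior must be nonempty and avoid all hubs. The ears we construct will be pairwise disjoint.

The whole construction uses at most $2(2mr+b)\le p$ hub vertices as ends of ears. Before the padding in Step 3, it uses at most $p$ intact units. Within these limits we have:

**(P4)** Every first vertex can be reached from an unused vertex of some set $B$ through at most $\ell+1$ further unused intact units. The symmetric statement holds for last vertices.

For a good end this follows from (P2). An end of level $j$ has at least $d_j>|\mathcal X_j|+p$ neighbours, so it has an unused neighbour outside $\mathcal X_j$. Continue from the first vertex of that neighbour. By (P1), the units chosen are distinct, and the level increases until we reach a good end.

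Reserve the units $S_i,T_i$. Also reserve the earliest vertex of each set $A$ and the latest vertex of each set $B$. Construct the following *special ears*, each containing at most $4a+4$ units.

- For each $i$ modulo $k$, join the last vertex of $T_i$ to the first vertex of $S_{i+1}$ by a *virtual arc*. Extend the resulting path in both directions by (P4).
- For each reserved hub vertex, use (P3) and (P4) to construct an ear having that vertex as an end.

There are at most $k+2r$ special ears.

We claim that for any partition of the hubs into two nonempty sides, there is a further ear between the sides, in one direction or the other, containing at most $4a+4$ units.

Let $\Gamma'$ be the subdigraph of $\Gamma$ on the unused intact units. It is strongly connected. For each $U\in V(\Gamma')$, use (P4) to fix a hub $i(U)$ that reaches $U$ and a hub $j(U)$ reached from $U$. If $U=U'$ or $U\to U'$, we obtain a walk from $i(U)$ to $j(U')$ through at most $2\ell+4$ units. Removing repetitions of units gives an ear.

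If none of these ears joins the two sides, then connectivity of $\Gamma'$ puts all the hubs $i(U)$ and $j(U)$ on one side. Take a hub on the other side. By (P3), an unused vertex of its set $B$ sends an arc to some $U\in V(\Gamma')$. Continuing to $j(U)$ proves the claim.

Apply the claim repeatedly to construct $m$ spanning trees on the set of hubs, ignoring directions. Their edges are at most $mr$ disjoint ears, called *tree ears*.

### Step 3: return ears

For every tree ear, say from hub $i$ to hub $j$, use (P3) to choose:

- an unused vertex in the set $B$ of hub $j$, and an unused intact *source unit* to whose first vertex it sends an arc;
- an unused vertex in the set $A$ of hub $i$, and an unused intact *sink unit* from whose last vertex it receives an arc.

Next *pad* every spare path and every unused marked intact unit, by attaching an unused unmarked neighbour at each of its two ends. This can be done greedily, since there are at most $\kappa/100$ such paths and every end has at least $\kappa$ neighbours.

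Delete from $\Gamma$ all marked, used and padding units, except the source and sink units. At most $3\kappa/100+p$ units are deleted, so the remainder is $p$-strong. Menger's theorem joins the source units to the sink units by disjoint paths, with some pairing. With the chosen hub vertices, these paths form the *return ears*.

Let $\mathcal M_0$ be the multidigraph on the hubs whose arcs are the tree ears and the return ears. Every hub has equal in-degree and out-degree in $\mathcal M_0$. Every cut is crossed by at least $m$ tree ears. Hence every cut of $\mathcal M_0$ has at least $m/2$ arcs in each direction.

### Step 4: covering the remaining vertices

The vertices outside the hubs and ears are partitioned into padded paths and unused unmarked units. Merge these paths, and call the at most $a$ resulting paths *loose*. Each of their ends is good or has level at least $1$. In case (II), all their ends are therefore good.

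In case (I), we repair the ends in rounds $j=1,\dots,\ell$. We allow a return ear to be *dissolved*: its interior becomes a loose path, and each end of that path keeps its hub neighbour in reserve. We call such an end *anchored*. At the start of round $j$ there are at most $a$ loose paths, and each of their ends is anchored, good, or of level at least $j$.

Let $x$ be an unanchored end of level $j$ of a loose path. By symmetry, suppose it is a first vertex. Choose an in-neighbour $y$ of $x$ such that:

- $y$ is on no special ear or tree ear;
- neither $y$ nor a vertex next to $y$ on its loose path or return ear belongs to $\mathcal X_j$.

At most $p+3|\mathcal X_j|<d_j$ vertices are excluded, so $y$ exists. It is not a hub vertex, since hub vertices are marked.

If $y$ is on a return ear, dissolve that ear. Delete $y$ from its path and put it in front of $x$. This is also valid when $x$ and $y$ lie on the same path. Now $x$ is no longer a first vertex. Any new end is $y$ or a vertex formerly next to $y$, so it is good or has level greater than $j$.

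After at most $2a$ such moves, no unanchored end of level $j$ remains. Merge the loose paths and start the next round. In total, at most $2a\ell\le4a^2$ return ears are dissolved.

In both cases, every end of a loose path is now good or anchored. Turn the at most $a$ loose paths into ears, using (P2) or the reserved neighbours. The ears now cover all vertices outside the hubs.

### Step 5: balancing

Let $\mathcal M$ be the multidigraph of all current ears. It differs from $\mathcal M_0$ by adding or deleting at most $b$ arcs. Hence the sum of the positive values of out-degree minus in-degree is at most $b$.

Call an ear *ordinary* if it is not special. Call an ordered pair of distinct hubs *rich* if at this point at least $a+b+k$ ordinary ears run from the first to the second. Every cut has at least
$$m/2-4a^2=r^2(a+b+k)$$
ordinary ears in each direction. So the rich pairs form a strongly connected digraph on the hubs.

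If $\mathcal M$ is unbalanced, take a path of rich pairs from a hub with excess out-degree to a hub with excess in-degree. For each pair on this path, apply Lemma 4 once to the interiors of its ordinary ears. Reattach the resulting paths to the former hub neighbours of their ends. This removes one ear for that pair and keeps all interior vertices covered.

After at most $b$ such operations, $\mathcal M$ is balanced. Every rich pair retains at least $a+k$ ordinary ears throughout, so each application of Lemma 4 is valid.

Using rich pairs, we can therefore form a closed trail through the $k$ ears with virtual arcs, in their cyclic order. Since $\mathcal M$ is balanced and connected, splicing in closed trails extends this to an Euler tour with the same order of virtual arcs.

Whenever the tour enters a hub at $u\in A$ and leaves at $v\in B$, use the arc $uv$. Insert the vertices of $A$ that lie on no ear, in transitive order, directly after the earliest vertex of $A$. Insert those of $B$ directly before the latest vertex of $B$. These two vertices lie on special ears, so both insertions are possible.

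We obtain a cycle through all vertices. Deleting the virtual arcs leaves the required $k$ paths. ∎

## 4. Absorbing a highly connected set

**Lemma 6.** For all $\alpha,k$ there is $\tau$ with the following property. Let $\alpha(D)\le\alpha$, let $K\subseteq V(D)$ contain no terminal, and let $D[K]$ be $\tau$-strong. Suppose that a linkage $L$ misses at most one vertex of $K$. Then there is a linkage with vertex set $V(L)\cup K$. Moreover, for all but at most $\tau$ vertices $v\in K$, there is a linkage with vertex set $(V(L)\cup K)\setminus\{v\}$.

*Proof.* Put
$$q=(\alpha+1)!,\qquad N=(\alpha+1)q^2,\qquad \lambda=(2k+\alpha)(\alpha+1)N,\qquad \tau=\lambda+1+f(\alpha,k+\alpha).$$

Starting from $L$, we maintain a partition of $V(L)$ into paths such that:

- every $s_i$ is a first vertex and every $t_i$ is a last vertex;
- all other ends lie in $K$;
- no path runs from $s_i$ to $t_j$ with $i\ne j$.

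An index $i$ is *open* if $s_i$ and $t_i$ lie on different paths. An *excursion* is a subpath outside $K$ whose predecessor and successor both exist and lie in $K$.

To *compress* $\alpha+1$ excursions, replace them by the $\alpha$ paths given by Lemma 4. Join each new path to the former predecessor of its first vertex and the former successor of its last vertex. One predecessor and one successor become ends.

Apply the following operations for as long as possible.

**(a)** Delete an arc with both ends in $K$.

**(b)** If $\alpha+1$ terminal-free paths contain excursions, compress one excursion from each. No cycle arises, since the excursions come from different paths.

**(c)** Suppose that a path $P$ has at least $(\alpha+1)N$ excursions. Take consecutive blocks $0,\dots,\alpha$ of $N$ excursions each. For $1\le j\le N$, fix a compression of the $j$-th excursions of these blocks. It defines a partial injection $\pi_j$ on $\{0,\dots,\alpha\}$: the new path starting in block $i$ ends in block $\pi_j(i)$. The domain has size $\alpha$, so there are $(\alpha+1)q$ possible maps. Choose $q$ indices $j$ giving the same map $\pi$, and perform these $q$ compressions simultaneously.

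We check that (c) is valid. Let $u_i$ precede the first replaced excursion of block $i$, and let $v_i$ follow the last one. Following the new arcs from $u_i$ leads to $v_{\pi^q(i)}$ if $\pi^q(i)$ is defined, and otherwise stops in $K$. If $i$ lies on a cycle of $\pi$, then $\pi^q(i)=i$. For every other $i$, the value $\pi^q(i)$ is undefined, and there is at least one such $i$.

Within the blocks, a walk meets the compressions in increasing order of $j$. From $v_i$ it continues along $P$ to $u_{i+1}$, or to the end of $P$ if $i=\alpha$. Thus no cycle is created. The first and last vertices of $P$ now lie on different paths, and all new ends lie in $K$.

Every operation increases the number of paths, so the process stops. At that point at most $2k+\alpha$ paths have more than one vertex, and each contains at most $(\alpha+1)N$ vertices of $K$. Let $K_0$ be the set of vertices of $K$ on these paths, so $|K_0|\le\lambda$.

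Since $|K\cap V(L)|>\lambda$, some operation was performed. The first operation opened an index, and an open index stays open.

Let $K'$ be either $K$ or $K\setminus\{v\}$ with $v\notin K_0$. Delete from $K'$ the internal vertices of the nontrivial paths. The remainder induces an $f(\alpha,k+\alpha)$-strong digraph. Use a spanning linkage of this digraph, given by Theorem 1, to join the path of $s_i$ to the path of $t_i$ for every open $i$. For one open index, route this connection through all the terminal-free nontrivial paths, of which there are at most $\alpha$. This requires between $1$ and $k+\alpha$ pairs, and their ends are distinct.

The resulting linkage has vertex set $(V(L)\setminus K)\cup K'$. ∎

## 5. Decomposing a linkage

We write $E(H)$ for the arc set of a linkage $H$. For a digraph $F$ on $V(H)$, define the *exchange digraph* $G(H,F)$ on the node set $E(H)$. For $e\ne e'$, it has an arc $e\to e'$ if $F$ has an arc from the tail of $e$ to the head of $e'$.

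We show that a highly connected part of this digraph allows rerouting, and that otherwise $H$ has a useful decomposition.

For $Y\subseteq E(H)$, call a component of $H-Y$ *outer* if it contains a terminal, and *inner* otherwise. There are at least $|Y|-k$ inner components. Each runs from a head of an arc of $Y$ to a tail of an arc of $Y$.

**Lemma 7.** Let $F$ be $(\alpha,c)$-tame. Suppose that $Y$ induces a $\kappa$-strong subdigraph of $G(H,F)$, where $\kappa\ge g(\alpha,k,c)+3k+1$. Let $\mathcal U$ be a family of at least $|Y|-k-1$ disjoint paths on vertices of the inner components, each running from a head of an arc of $Y$ to a tail of an arc of $Y$.

Then there is a linkage whose vertices are exactly those of $\mathcal U$ and the outer components. It uses only arcs of $\mathcal U$, the outer components, $Y$ and $F$.

*Proof.* Let $F'$ be the restriction of $F\cup Y$ to the vertices of $\mathcal U$. It is $(\alpha,c)$-tame. We show that $\Gamma(F',\mathcal U)$ is $(\kappa-k-1)$-strong. It has at least $\kappa-k$ nodes.

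Let $\mathcal U_1,\mathcal U_2$ be disjoint nonempty sets of units with no arc from the first to the second. Let $Y_1\subseteq Y$ consist of the arcs whose tails are last vertices of $\mathcal U_1$. Let $Y_2\subseteq Y$ consist of the arcs whose heads are first vertices of $\mathcal U_2$.

The sets $Y_1,Y_2$ are disjoint, since a common arc would belong to $F'$. Also, $G(H,F)$ has no arc from $Y_1$ to $Y_2$. Hence $|Y|-|Y_1|-|Y_2|\ge\kappa$. As $|Y_i|=|\mathcal U_i|$, this gives
$$|\mathcal U|-|\mathcal U_1|-|\mathcal U_2|\ge\kappa-k-1,$$
as claimed.

Consider a path of $H$ that meets $Y$. Its first arc in $Y$ has at least $\kappa$ out-neighbours in $Y$. So the last vertex of its initial outer component has $F$-arcs to the first vertices of at least $\kappa-k-1\ge2k$ units. The symmetric statement holds for its final outer component. Choose distinct such units $S_i,T_i$ for all paths meeting $Y$, and apply Proposition 5(II). ∎

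Call $Z\subseteq E(H)$ *$w$-closed* if, for all $Z_1\subseteq Z$ and $Z_2\subseteq E(H)\setminus Z$, the digraph $D$ has at most $w(|Z_1|+|Z_2|)$ arcs from tails of $Z_1$ to heads of $Z_2$.

Call $H$ *$w$-decomposable* if:

1. $V(H)$ can be partitioned into at most $w$ sets inducing acyclic subdigraphs of $D$; and
2. $E(H)$ can be recursively split into two parts, down to single arcs, so that every set arising is a difference of two $w$-closed sets.

The next proof uses the boundary-halving argument familiar from treewidth.

**Lemma 8.** Let $F$ be a spanning subdigraph of $D[V(H)]$ such that every set $S\subseteq V(H)$ spans at most $c|S|$ arcs of $D$ outside $F$. If $G=G(H,F)$ has no $\kappa$-strong subdigraph, then condition 2 holds with $w=3\kappa+c$.

*Proof.* Call $Z\subseteq V(G)$ *sparse* if $G$ has at most $3\kappa(|Z_1|+|Z_2|)$ arcs from $Z_1$ to $Z_2$ whenever $Z_1\subseteq Z$ and $Z_2\subseteq V(G)\setminus Z$. Every sparse set is $(3\kappa+c)$-closed.

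A *state* for a set $Y$ is a partition $(Z,W,Z^*)$ of $V(G)$ such that:

- $Y\subseteq W$ and $|W\setminus Y|\le2\kappa$;
- each arc from $Z$ to $W\cup Z^*$, and each arc from $W$ to $Z^*$, can be charged to one of its ends outside $W$, with at most $\kappa$ charges per node.

In a state, both $Z$ and $Z\cup Y$ are sparse. Indeed, the only uncharged arcs leaving either set go from $Y$ to $W\setminus Y$, and each node is the tail of at most $2\kappa$ of them. Thus $Y$ is a difference of sparse sets.

Start with $Y=W=V(G)$, and use induction on $|W|$. If $|W|\le\kappa$, every subset of $Y$ is sparse, so we may split $Y$ arbitrarily.

Otherwise take a separation $(W_1,W_0,W_2)$ of $G[W]$. Both partitions
$$(Z,\;W_1\cup W_0,\;Z^*\cup W_2)\qquad\text{and}\qquad(Z\cup W_1,\;W_2\cup W_0,\;Z^*)$$
satisfy the charging condition. In the first, charge the arcs from $W_0$ to $W_2$ to their heads. In the second, charge the arcs from $W_1$ to $W_0$ to their tails.

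Choose $i\in\{1,2\}$ with $|W_i\setminus Y|\le\kappa$. The partition with middle part $W_i\cup W_0$ is a state for $Y\cap W_i$. The other partition is a state for $Y\setminus W_i$. Both middle parts are smaller than $W$. Split $Y$ into these two sets, ignoring an empty one, and apply induction. ∎

## 6. Finding a decomposable linkage

Let $\omega:V(D)\to\mathbb Z$ have $O(n)$-bit values and pairwise distinct subset sums. A linkage is *optimal* if it maximises the weight of its vertex set.

**Lemma 9.** Given $D$ with $\alpha(D)\le\alpha$, the terminals, $\omega$ and an integer $w\ge1$, there is an algorithm running in time $n^{O(\alpha w^3+k)}$ that returns a linkage or nothing. If some optimal linkage is $w$-decomposable, it returns an optimal linkage.

*Proof.* In this proof, a *forest* is a union of disjoint paths of $D$, each with at least one arc. We identify it with its arc set. Its *type* is the set of pairs (first vertex, last vertex) of its paths. For $Q\subseteq V(D)$, let $N_w(Q)$ be the set of vertices with more than $w$ in-neighbours in $Q$.

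Let $H$ be optimal and $w$-decomposable.

**Describing closed sets.** Let $Z$ be $w$-closed. Write $T$ for the set of tails of $Z$, and $J$ for the set of heads of $E(H)\setminus Z$.

The set $T\cap J$ spans at most $2w|T\cap J|$ arcs, so $|T\cap J|\le(4w+1)\alpha$. Its members are the vertices at which $H$ passes from an arc outside $Z$ to an arc in $Z$. Hence membership in $Z$ changes only $O(\alpha w+k)$ times along $H$. Every vertex of $H$ outside $T\cup J$ is a terminal or a place where membership changes.

An acyclic digraph has an independent set containing an in-neighbour of every other vertex: choose it greedily in topological order. In each of the at most $w$ acyclic classes of $T$, remove such a set $w+1$ times in succession. Let $Q$ be the set of all removed vertices. Then
$$|Q|\le\alpha w(w+1),\qquad T\setminus Q\subseteq N_w(Q).$$

Put $J'=N_w(Q)\cap J$. Closedness gives $(w+1)|J'|\le w(|Q|+|J'|)$, so $|J'|\le w|Q|$. Therefore $N_w(Q)\cap V(H)$ differs from $T$ in $O(\alpha w^3+k)$ vertices.

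Now let $Y=Z'\setminus Z$ be a set in the decomposition. Each end of a path of $Y$ is a terminal or a place where membership in $Z$ or $Z'$ changes. Apart from these ends, $V(Y)$ is the difference of the tail sets of $Z'$ and $Z$.

Consequently there is a bound $q=O(\alpha w^3+k)$ with the following properties. The forest $Y$ has at most $q$ paths, and the family
$$\mathcal S=\bigl\{(N_w(Q')\setminus N_w(Q))\mathbin{\triangle}Q'' : Q,Q',Q''\subseteq V(D),\ |Q|,|Q'|,|Q''|\le q\bigr\}$$
contains a set $S_Y$ with $S_Y\cap V(H)=V(Y)$. The family $\mathcal S$ has size $n^{O(q)}$ and can be listed without knowing $H$.

**The algorithm.** Keep a table indexed by a type with at most $q$ pairs and a set $S\in\mathcal S$. Initially it is empty.

Perform $n$ rounds. The candidates in a round are all single arcs, all stored forests, and all unions of two stored forests that are again forests. For each index, store a candidate of maximum vertex weight among those of the given type with vertex set contained in $S$.

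At the end, return a heaviest stored forest of type $\{(s_i,t_i):1\le i\le k\}$, if there is one. The running time is $n^{O(q)}$.

**Correctness.** Call a forest a *copy* of $Y$ if it has the same type and vertex set as $Y$.

Suppose that a forest $Y'$ has the type of $Y$ and lies in $S_Y$. Since $S_Y\cap V(H)=V(Y)$, replacing $Y$ by $Y'$ in $H$ gives a linkage. By optimality, $\omega(V(Y'))\le\omega(V(Y))$. Equality forces $V(Y')=V(Y)$, because subset sums are distinct. So once a copy of $Y$ is a candidate, a copy of $Y$ is stored in that round and in every later round.

If $Y$ splits into $Y_1$ and $Y_2$, the union of a copy of $Y_1$ and a copy of $Y_2$ is a copy of $Y$. The decomposition has depth less than $n$. By induction from single arcs, a copy of $E(H)$ is stored after $n$ rounds. ∎

## 7. Proofs of the algorithmic theorems

Write $V(D)=\{v_1,\dots,v_n\}$.

### Proof of Theorem 2

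Put $\omega(v_i)=-2^{n+1}-2^i$. Subset sums are distinct, and an optimal linkage has the fewest vertices. Suppose that a linkage exists, and let $H$ be optimal.

No path of $H$ has an arc of $D$ skipping forward along it. So the odd-position vertices of each path induce an acyclic subdigraph, as do the even-position vertices. Thus $V(H)$ splits into $2k$ acyclic sets, and $F=D[V(H)]$ is $(\alpha,2k)$-tame.

Put $\kappa=g(\alpha,k,2k)+3k+1$. Suppose that some set $Y$ induces a $\kappa$-strong subdigraph of $G(H,F)$. Apply Lemma 7 with $\mathcal U$ consisting of all inner components but one. This gives a linkage with fewer vertices, a contradiction.

By Lemma 8 with $c=0$, the linkage $H$ is $3\kappa$-decomposable. As $\kappa$ depends only on $\alpha$ and $k$, Lemma 9 finds an optimal linkage in polynomial time. ∎

For Theorem 3 we need one more lemma. It is the only source of the logarithmic factors.

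**Lemma 10.** An $n$-vertex digraph with no $\kappa$-strong subdigraph has a vertex order in which every set $S$ spans at most $\kappa(1+\log_2n)|S|$ backward arcs.

*Proof.* We show by induction that each backward arc can be charged to one of its ends, with at most $\kappa(1+\log_2n)$ charges per vertex. This is clear for $n\le\kappa$.

Otherwise take a separation $(W_1,W_0,W_2)$. By symmetry under reversing arcs and order, assume $|W_1|\le n/2$. Order $W_0\cup W_2$ and $W_1$ inductively, and place $W_1$ last. The new backward arcs go from $W_1$ to $W_0$; charge them to their tails. Each vertex of $W_1$ has at most $\kappa\log_2n$ old charges and fewer than $\kappa$ new ones. ∎

### Proof of Theorem 3

Remove the terminals from $R$, and take $\tau$ from Lemma 6.

**Reducing $R$.** While some $K\subseteq R$ induces a $\tau$-strong subdigraph, remove one vertex of $K$ from $R$, leaving $D$ unchanged. By Lemma 6, this does not change the answer.

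Such a set can be found in time $n^{O(\tau)}$. Guess $\tau$ vertices of $K$ and start with $W=R$. If $D[W]$ is not $\tau$-strong, take a separation $(W_1,W_0,W_2)$. The set $K$ lies in $W_0\cup W_1$ or in $W_0\cup W_2$, and a guessed vertex outside $W_0$ tells us which. Continue in that part. For a correct guess, this ends with a $\tau$-strong subdigraph.

We may therefore assume that $D[R]$ has no $\tau$-strong subdigraph.

**The optimal vertex set.** Put $\omega(v_i)=2^{n+1}-2^i$ for $v_i\in R$, and $\omega(v_i)=-2^i$ otherwise. Subset sums are distinct. Suppose that some linkage covers $R$, and let $U$ be the vertex set of an optimal linkage. Then $R\subseteq U$, and no linkage covering $R$ has its vertex set properly contained in $U$.

The digraph $D[U]$ has no $(2\tau+2k)$-strong subdigraph. Otherwise, deleting the terminals gives a $2\tau$-strong set $K\subseteq U$. By Lemma 6 and the minimality of $U$, all but at most $\tau$ vertices of $K$ belong to $R$. Then $D[K\cap R]$ is $\tau$-strong, a contradiction.

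By Lemma 10, there is an order of $U$ in which every set $S$ spans at most $c|S|$ backward arcs, where
$$c=\lceil(2\tau+2k)(1+\log_2n)\rceil .$$
The undirected graph of backward arcs is $2c$-degenerate. So $U$ splits into $2c+1$ sets that span only forward arcs, and these sets are acyclic in $D$.

Let $F$ consist of all forward arcs of $D[U]$. Then $F$ is $(\alpha,2c+1)$-tame, and $\alpha(F)\le a$, where $a=(2c+1)\alpha$.

**Minimising backward arcs.** Among the linkages with vertex set $U$, choose $H$ with the fewest backward arcs. Put
$$\kappa=g(\alpha,k,2c+1)+3k+2a+1 .$$
We claim that $G(H,F)$ has no $\kappa$-strong subdigraph.

Suppose that $Y$ induces one. Choose $e\in Y$ whose tail $u$ is latest in the order. The node $e$ has at least $\kappa$ out-neighbours in $Y$, and their heads are later than $u$. At least $\kappa-k\ge2a+1$ of these heads begin inner components of $H-Y$. Each such component ends at a tail of $Y$, which is no later than $u$. So each contains a backward arc.

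Take $2a+1$ of these components and designate one backward arc in each. This arc divides its component into a front and a back. On the vertices of these components, let $F'$ consist of the arcs of $F$ with both ends in fronts or both ends in backs. Then $\alpha(F')\le2a$, so Lemma 4 replaces the $2a+1$ components by $2a$ paths.

No available arc goes from a back to a front. Hence each new path contains at most one designated arc, and some designated arc has disappeared.

Apply Lemma 7 to these $2a$ paths together with the other inner components. We obtain a linkage with vertex set $U$ that uses only arcs of $H$ and $F$ and omits a backward arc of $H$. This contradicts the choice of $H$ and proves the claim.

**Conclusion.** By Lemma 8, the optimal linkage $H$ is $w$-decomposable for
$$w=3\kappa+2c+1=(\log n)^{O(1)}.$$
Run the algorithm of Lemma 9 with this $w$, and answer yes exactly when it returns a linkage covering $R$. A positive answer is always correct, and we have shown that it is given whenever such a linkage exists. The running time is $2^{(\log n)^{O(1)}}$. ∎

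## References

1. J. Ai and Y. Shi, A quadratic refinement of Jackson's Chvátal–Erdős condition for Hamilton cycles in digraphs, arXiv:2606.08401.
2. J. Bang-Jensen, Y. Manoussakis and C. Thomassen, A polynomial algorithm for Hamiltonian-connectedness in semicomplete digraphs, *J. Algorithms* 13 (1992).
3. J. Bang-Jensen and Y. Wang, Strong arc decompositions of split digraphs, arXiv:2309.06904.
4. V. Chvátal and P. Erdős, A note on Hamiltonian circuits, *Discrete Math.* 2 (1972).
5. M. Chudnovsky, A. Scott and P. Seymour, Disjoint paths in tournaments, arXiv:1411.6226.
6. M. Chudnovsky, A. Scott and P. Seymour, Disjoint paths in unions of tournaments, arXiv:1604.02317.
7. F. V. Fomin, P. A. Golovach, N. Jedličková, J. Kratochvíl, D. Sagunov and K. Simonov, Path cover, Hamiltonicity, and independence number: an FPT perspective, STOC 2026; arXiv:2403.05943.
8. S. Fortune, J. Hopcroft and J. Wyllie, The directed subgraph homeomorphism problem, *Theoret. Comput. Sci.* 10 (1980).
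9. A. Fradkin and P. Seymour, Edge-disjoint paths in digraphs with bounded independence number, *J. Combin. Theory Ser. B* 110 (2015).
10. T. Gallai and A. N. Milgram, Verallgemeinerung eines graphentheoretischen Satzes von Rédei, *Acta Sci. Math. (Szeged)* 21 (1960).
11. B. Jackson, A Chvátal–Erdős condition for Hamilton cycles in digraphs, *J. Combin. Theory Ser. B* 43 (1987).
12. B. Jackson and O. Ordaz, Chvátal–Erdős conditions for paths and cycles in graphs and digraphs. A survey, *Discrete Math.* 84 (1990).
13. N. Jedličková and J. Kratochvíl, Hamiltonian path and Hamiltonian cycle are solvable in polynomial time in graphs of bounded independence number, arXiv:2309.09228.
14. D. Kühn, J. Lapinskas, D. Osthus and V. Patel, Proof of a conjecture of Thomassen on Hamilton cycles in highly connected tournaments, *Proc. London Math. Soc.* 109 (2014).
15. D. Kühn and D. Osthus, A survey on Hamilton cycles in directed graphs, *European J. Combin.* 33 (2012).
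16. C. Li and B. Ning, A near-linear Chvátal–Erdős condition for Hamilton cycles in digraphs, arXiv:2610.10292.
17. Z. Liu and J. Zhou, A Chvátal–Erdős type condition for supereulerian digraphs with $\alpha_2=4$, arXiv:2608.29101.
18. A. Pokrovskiy, Highly linked tournaments, arXiv:1406.7552.
19. C. Thomassen, Connectivity in tournaments, in *Graph Theory and Combinatorics*, Academic Press, 1984.
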